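\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{algorithmic}
\usepackage{algorithm}
\usepackage[margin=1.05in]{geometry}

\def\EE{\mathbb E}
\def\RR{\mathbb R}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\qed}{\hfill$\square$\bigskip}
\newcommand{\proof}{\noindent{\bf Proof}~~}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{On the Parallel Complexity of Approximating Saddle Points\\ Over Convex Sets Without Randomization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a convex-concave function on two convex sets of total dimension $N$, we ask how many rounds a deterministic algorithm needs to find an $\eps$-saddle point if it may make $q\ge N$ oracle calls in each round. For sets given by membership oracles, we prove that $\Omega((N/\ln q)^2\ln\frac1\eps)$ rounds are necessary, even for a linear payoff of width one. Since $O^*(N^2)$ sequential calls suffice, polynomially many processors save only logarithmic factors. With separation and subgradient oracles, we show that the number of rounds is $\min\{N,(N/\ln q)^2\}$ up to logarithmic factors. Moreover, for $\eps\le 1/N$, even $2^{\sqrt N}$ processors improve on the center-of-gravity method by at most a constant factor. This settles, for deterministic algorithms, Nemirovski's 1994 problem on the parallel complexity of nonsmooth convex optimization, where the previous lower bound was of order $\sqrt N$. It also shows that the known parallel speed-ups cannot be derandomized. Our main tool is an adversary that answers a whole round at once by solving a transportation problem, so that the subgradient at each query can still be chosen from a set of large Gaussian measure.
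\end{abstract}

\section{Introduction}\label{intro}

Consider a zero-sum game in which the minimizer picks a point of a bounded convex set $X\subseteq\RR^m$, the maximizer picks a point of a bounded convex set $Y\subseteq\RR^n$, and the payoff $F(x,y)$ is continuous, convex in $x$ and concave in $y$. A pair $(\hat x,\hat y)\in X\times Y$ is an \emph{$\eps$-saddle point} if
\[
F(\hat x,y)-F(x,\hat y)\le\eps\qquad\text{for all }x\in X,\ y\in Y.
\]
We write $N=m+n$. When $F$ does not depend on $y$, this is the problem of minimizing a convex function over a convex set.

For matrix games, Grigoriadis and Khachiyan \cite{GK95} found a randomized form of fictitious play that is highly parallel and reads only a small part of the matrix. They also showed that a deterministic algorithm must read a constant fraction of it. Elbassioni, Makino, Mehlhorn and Ramezani \cite{EMMR13} carried the algorithm over to convex sets that are known only through membership oracles. Later work showed that, for such oracle problems, making many calls at the same time can reduce the number of steps by a polynomial factor \cite{DBW12,BJLLS19,CGJS23}. All of these methods are randomized.

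Whether they have to be is the deterministic case of a problem of Nemirovski \cite{Nem94}. Convex minimization with one subgradient oracle takes $\Theta(N\ln\frac1\eps)$ steps, and he asked how far $q$ copies of the oracle can reduce this number. For polynomial $q$ he proved a lower bound of order $N^{1/3}\ln\frac1\eps$, up to logarithmic factors. Bubeck, Jiang, Lee, Li and Sidford \cite{BJLLS19} raised the exponent to $1/2$. To our knowledge, nothing stronger was known for deterministic algorithms, even with membership oracles.

In this paper, we show that without randomization the extra copies are of almost no use. With subgradients, the number of rounds stays linear in $N$ until $q$ reaches about $2^{\sqrt N}$, and this threshold is the right one. With membership oracles and polynomial $q$, the number of rounds stays nearly \emph{quadratic} in $N$.

\section{Our Results}

We work under the assumptions of \cite{EMMR13}:\smallskip

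(A1) Each of $X$ and $Y$ contains a known ball of radius $1/R$ and lies in the ball of radius $R$ about the origin.

(A2) The width is at most one, that is, $|F|\le1$ on $X\times Y$.\smallskip

In the \emph{membership model}, a call tests whether a point belongs to $X$ or to $Y$, or returns an exact value of $F$. In the \emph{separation model}, a negative answer also comes with a separating hyperplane. A value at an interior point comes with a subgradient in $x$ and a supergradient in $y$. As usual, the algorithm must be correct for every valid choice of these vectors.

An algorithm proceeds in \emph{rounds} of at most $q$ calls, chosen from the answers to earlier rounds. Computation between rounds is free. Throughout, $0<\eps\le1/100$ and $N\le q\le e^{cN}$, where $c>0$ is a small absolute constant. (A lower bound for $q=N$ also holds for smaller $q$.) The notation $O^*(\cdot)$ hides powers of $\ln(NR/\eps)$.

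\begin{theorem}\label{t1}
In the membership model, every deterministic algorithm for finding an $\eps$-saddle point needs
\[
\Omega\left(\Big(\frac N{\ln q}\Big)^2\ln\frac1\eps\right)
\]
rounds, even if $R\le20\sqrt N$ and $F$ is a linear function known in advance. There is a deterministic algorithm that solves every instance with $O(N^2\ln^3\frac{NR}\eps)$ calls, made one at a time.
\end{theorem}

\begin{theorem}\label{t2}
In the separation model, every deterministic algorithm needs
\[
\Omega\left(\min\Big\{N,\Big(\frac N{\ln q}\Big)^2\Big\}\ln\frac1\eps\right)
\]
rounds, again even if $R\le20\sqrt N$ and $F$ is linear and known. There is a deterministic algorithm that solves every instance in $O\big(\min\{N,(N/\ln q)^2\ln^{O(1)}N\}\ln\frac R\eps\big)$ rounds.
\end{theorem}

Thus, for $q\le2^{\sqrt N}$, $\eps\le1/N$ and $20\sqrt N\le R\le N^{O(1)}$, the answer in the separation model is $\Theta(N\ln\frac1\eps)$, exactly as for $q=1$.

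The difficulty can also be put into the function, with the domain known. Part (i) below is the setting of \cite{Nem94}, and part (ii) is that of \cite{BJLLS19}.

\begin{theorem}\label{t3}
Suppose that a deterministic algorithm minimizes a convex function $f:\RR^N\to\RR$ to within $\eps$, using values and subgradients.
\begin{itemize}
\item[(i)] If $f$ is $1$-Lipschitz in $\ell_\infty$ and has a minimizer in $[-1,1]^N$, then $\Omega(\frac N{\ln q}\ln\frac1\eps)$ rounds are needed.
\item[(ii)] If $f$ is $1$-Lipschitz in $\ell_2$ and has a minimizer in the unit ball, then $\Omega(\min\{\eps^{-2},K\})$ rounds are needed, where $K=\min\{N,(N/\ln q)^2\}$. For $\eps\le1/N$ the bound is $\Omega(K\ln\frac1\eps)$.
\item[(iii)] If in (ii) only values are available, then $\Omega(\frac N{\ln q}\min\{\eps^{-2},\frac N{\ln q}\})$ rounds are needed. For $\eps\le1/N$ the bound is $\Omega((N/\ln q)^2\ln\frac1\eps)$.
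\end{itemize}
\end{theorem}

By (ii), for $q\le2^{\sqrt N}$ the subgradient method is optimal, up to a constant factor, in the whole range $\eps\ge N^{-1/2}$.

\section{Consequences for the use of randomization}

\subsection{Polynomial separations}

For polynomial $q$, our bounds compare with known randomized algorithms as follows.

\begin{center}
\begin{tabular}{lll}
Problem & Deterministic rounds & Randomized rounds\\ \hline
Linear optimization, membership oracle & $\Omega(N^2/\ln^2N)$ & $O^*(N)$ \cite{LSV18}\\
Cube, subgradients, constant $\eps$ & $\Omega(N/\ln N)$ & $O^*(N^{1/3})$ \cite{CGJS23}\\
Ball, subgradients, $\eps=N^{-1/2}$ & $\Omega(N)$ & $O^*(N^{2/3})$ \cite{BJLLS19}
\end{tabular}
\end{center}

\noindent In the first line, the finite differences by which \cite{LSV18} computes a separating hyperplane are evaluated simultaneously. The second line is a nearly cubic gap on Nemirovski's own problem.

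\subsection{The number of random bits}

Suppose that an algorithm uses at most $r$ random bits. Running it with all $2^r$ seeds side by side gives a deterministic procedure with $2^rq$ calls per round. Our adversaries make \emph{every} point of the last round a bad solution, so they defeat all seeds at once. Hence all our lower bounds remain true with $\ln q$ replaced by $r+\ln q$, even if the algorithm need only succeed with positive probability. For example, for polynomial $q$, an algorithm that uses $o(N)$ rounds on the ball at accuracy $N^{-1/2}$ needs $\omega(\sqrt N)$ random bits.

\section{Relation to Previous Work}\label{related}

\noindent{\bf Parallel lower bounds.}~ Nemirovski's construction \cite{Nem94} is a maximum of affine functions with random slopes, shifted so that each round reveals only one of them. It was developed further in \cite{BS18,DG20}. Bubeck et al.\ \cite{BJLLS19} added a ``wall'' that makes distant queries uninformative, and reached $\sqrt N$ rounds up to logarithmic factors. In these works the function is drawn before the algorithm runs. We keep the idea of revealing random directions one at a time, and the classical passage to a smaller scale that yields the factor $\ln\frac1\eps$ \cite{NY83}. What is new is that each direction is replaced by a cluster of nearby slopes fitted to the queries, and that the choice of the cluster is postponed for many rounds.

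\medskip\noindent{\bf Parallel algorithms.}~ The speed-ups of \cite{DBW12,BJLLS19,CGJS23,JST24} smooth the objective by convolution and estimate the smoothed function from random samples. Our results show that no deterministic choice of polynomially many sample points can replace these samples.

\medskip\noindent{\bf The total number of calls.}~ Protasov \cite{Pro96} minimized a convex function deterministically from $O^*(N^2)$ values. Lee, Sidford and Vempala \cite{LSV18} gave a randomized algorithm with $O^*(N^2)$ membership calls. Nearly quadratic lower bounds on the number of calls were proved recently, by Kerger \cite{Ker26} for deterministic algorithms with values, in \cite{ZZQL26,Dorn26} for randomized ones, and by Vempala \cite{Vem26} for membership oracles. Such bounds say nothing about rounds once $q\ge N^2$. Our sequential upper bounds follow the lines of \cite{Pro96,NOR10} and are included to show that the lower bounds are tight.

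\medskip\noindent{\bf Transportation, discrepancy and nets.}~ Lemma~\ref{l-round} is a version, with lower bounds on the weights, of the variational construction of power diagrams with prescribed cell measures \cite{AHA98}. Keeping a random walk orthogonal to the constraints that have become tight is an idea from discrepancy theory \cite{LM15}. The threshold $2^{\sqrt N}$ also occurs in Matou\v sek's lower bound for weak $\eps$-nets \cite{Mat02}, and our parallel algorithm is based on a weak net.

\section{The Adversary}\label{adv}

Fix a deterministic procedure that asks, in each round, for the values of an unknown convex function on $\RR^d$ at no more than $q\ge d$ points. Put $L=\ln q$. We build the function while answering.

The adversary keeps a convex function $\phi$, which only increases, and a list of pairs $(x_i,h_i)\in\RR^d\times\RR$. A \emph{real} pair records a query and its answer. The other pairs are upper bounds that the adversary imposes on its own future choices. For a slope $g\in\RR^d$, define
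\[
\beta(g)=\min_i\,\big(h_i-\ip g{x_i}\big),\qquad \ell_g(x)=\ip gx+\beta(g).
\]
Thus $\ell_g$ is the highest affine function of slope $g$ that lies below all current pairs. The \emph{cell} of the pair $(x_i,h_i)$ is the closed convex set
\[
\{g:\ \ell_g(x_i)=h_i\}=\{g:\ h_i+\ip g{x_j-x_i}\le h_j\text{ for all }j\}.
\]
A real pair is \emph{pending} if $\phi(x_i)<h_i$. It is \emph{settled} by picking any $g$ in its cell and replacing $\phi$ by $\max\{\phi,\ell_g\}$. We call such an $\ell_g$ a \emph{piece}; it is not altered when pairs are added later.

The plan is as follows. We answer so that every pending pair has a cell of Gaussian measure at least $q^{-O(T)}$ after $T$ rounds. As long as $TL$ is small compared with $d$, a single random vector $v$ is close to all these cells. We can then settle all pending pairs with slopes close to $v$, so that all the new pieces decrease in the direction $-v$. These $T$ rounds form an \emph{epoch}. A \emph{stage} consists of $k$ epochs with orthogonal vectors $v$, and after each of $S$ stages we pass to a smaller scale.

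The positive integers $k$ and $T$ are required to satisfy
\begin{equation}\label{par}
k\le c_0d,\qquad TL\le c_0d,\qquad kTL^2\le c_0d^2,\qquad\text{where }c_0=10^{-7}.
\end{equation}
In particular $d\ge10^7$. Let $\gamma$ be the standard Gaussian measure on $\RR^d$, and let $z\sim\gamma$. Put $\theta=1/10$ and $b_s=\theta^{2s}d/10$, and let $\mu_s$ be the law of $\theta^sz$. The adversary is given as Algorithm~\ref{alg}.

\begin{algorithm}[t]
\caption{The adversary}\label{alg}
\begin{algorithmic}[1]
\STATE $\phi:=0$; $a_0:=0$; the list is empty
\FOR{$s=0,\dots,S-1$}
\STATE append the \emph{anchor} $(a_s,b_s)$; $a:=a_s$; no vector is frozen
\FOR{$j=1,\dots,k$}
\STATE append the \emph{guard} $(a,2b_s)$
\STATE for $r=1,\dots,T$, answer a round by Lemma~\ref{l-round} with $\mu=\mu_s$ and $\eta=q^{-4r}$
\STATE draw $\xi$ uniformly from $\{\pm\sqrt{2/\pi}\}^d$; let $v_{s,j}:=\Pi\xi$, where $\Pi$ projects onto the orthogonal complement of the frozen vectors
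\STATE settle each pending pair with the point $g$ of its cell nearest to $\theta^sv_{s,j}$\label{settle}
\STATE $a:=a-\theta^sv_{s,j}$
\STATE freeze $v_{s,j}$, and every $v_{s-w,i}$ with $w\ge1$ and $|\ip{v_{s-w,i}}{v_{s,1}+\dots+v_{s,j}}|\ge2^wd/100$
\ENDFOR
\STATE $a_{s+1}:=a$
\ENDFOR
\RETURN $f:=\phi$ and $x^*:=a_S$
\end{algorithmic}
\end{algorithm}

If subgradients are requested, we take $T=1$ and supply them after line~\ref{settle}. They are subgradients of the updated $\phi$, and a repeated query gets the same one as before.

We write a slope chosen in line~\ref{settle} as $g=\theta^s(v_{s,j}+\delta)$ and call $\delta$ its \emph{correction}. We also put $u_s=v_{s,1}+\dots+v_{s,k}$, so that $a_{s+1}=a_s-\theta^su_s$. The vectors $v_{s,1},\dots,v_{s,k}$ are always orthogonal and of norm at most $\sqrt d$.

\section{Analysis}

The analysis has three parts. We first show that the answers are those of $f$. We then show that all answers are positive, with an explicit bound. Finally, we show that for a suitable outcome of the random choices every piece is nonpositive at $x^*$, so that $f(x^*)=0$.

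We use the Gaussian concentration inequality in the following form \cite{Mau91}: for every Borel set $C$ of positive measure,
\begin{equation}\label{conc}
\EE\exp\big(\dist(z,C)^2/4\big)\le1/\gamma(C).
\end{equation}

\subsection{Keeping the answers consistent}

\begin{lemma}\label{l-round}
Let the list be nonempty, let $\mu$ be a probability measure on $\RR^d$ with finite first moment, and let $\eta>0$. For any queries $y_1,\dots,y_p$ there are answers $t_i\ge\phi(y_i)$ such that, after the pairs $(y_i,t_i)$ are appended,
\begin{itemize}
\item[(a)] each new pair with $t_i>\phi(y_i)$ has a cell of $\mu$-measure at least $\eta$;
\item[(b)] each old cell has lost $\mu$-measure at most $p\eta$.
\end{itemize}
\end{lemma}
\proof
Let $\beta$ belong to the old list. For $t\in\RR^p$ put
\[
\beta_t(g)=\min\Big\{\beta(g),\ \min_i\big(t_i-\ip g{y_i}\big)\Big\},\qquad
\Psi(t)=\int\beta_t\,d\mu-\eta\sum_it_i.
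\]
The function $\Psi$ is continuous and at most $\int\beta\,d\mu-\eta\sum_it_i$. Hence it attains a maximum on $\{t:t_i\ge\phi(y_i)\text{ for all }i\}$. We answer with a maximizer $t$.

Suppose that $t_i>\phi(y_i)$, and let $C_i$ be the cell of $(y_i,t_i)$. Lower $t_i$ by a small $\alpha>0$. Then $\beta_t$ drops by $\alpha$ on $C_i$, and by at most $\alpha$ elsewhere. At any fixed $g\notin C_i$ it does not drop at all once $\alpha$ is small enough. By dominated convergence, $\Psi$ changes by $\alpha(\eta-\mu(C_i))+o(\alpha)$. This gives (a).

Next raise all the $t_i$ by $\alpha$. Then $\beta_t$ rises by $\min\{\alpha,\beta-\beta_t\}$, so $\Psi$ changes by $\alpha(\mu\{\beta_t<\beta\}-p\eta)+o(\alpha)$. Hence $\mu\{\beta_t<\beta\}\le p\eta$. A slope leaves an old cell only if $\beta_t(g)<\beta(g)$, which gives (b).
\qed

\begin{lemma}\label{l-epoch}
Suppose that $\phi(x_i)=h_i$ for all real pairs. Answer $T$ rounds by Lemma~\ref{l-round}, with a fixed $\mu$ and with $\eta=q^{-4r}$ in round $r$. Then every pending pair has a cell of measure at least $q^{-5T}$, and every earlier cell has lost measure at most $2q^{-3}$. After the pending pairs are settled in any way, $\phi(x_i)=h_i$ holds again for all real pairs.
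\end{lemma}
\proof
The rounds after round $r$ remove from any cell a measure of at most $q\sum_{r'>r}q^{-4r'}\le2q^{-3}q^{-4r}$. With $r=0$ this is the bound for earlier cells. A pending pair from round $r$ keeps at least $q^{-4r}/2\ge q^{-5T}$.

Every new answer is at least the old value of $\phi$, and every new piece lies below all pairs. So $\phi(x_i)\le h_i$ for all real pairs, and settling produces equality.
\qed

It follows that $f(x_i)=h_i$ for all real pairs. Since $\phi$ increases while its values at past queries stay fixed, a subgradient supplied at a query is also a subgradient of $f$. The procedure is deterministic, so when it is run on $f$ it makes exactly the queries that the adversary saw.

\subsection{Bounding the answers from below}

\begin{lemma}\label{l-anchor}
The cell $G_s$ of the anchor $(a_s,b_s)$ has $\mu_s$-measure at least $0.98$ when the anchor is appended, and at least $3/4$ at the end of stage $s$. Every answer given by that time is at least $b_s$.
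\end{lemma}
\proof
We use induction on $s$. Initially $G_0=\RR^d$.

By Lemma~\ref{l-epoch}, the rounds of stage $s$ remove measure at most $2kq^{-3}\le0.01$ from $G_s$. A guard removes the slope $\theta^sz$ only if $-\ip z{v_{s,1}+\dots+v_{s,j}}>d/10$ for some $j$. Regard the orthogonal vectors $v_{s,i}$ as fixed. The variables $\ip z{v_{s,i}}$ are then independent, with variance at most $d$. By Kolmogorov's inequality, all guards together remove measure at most $100k/d\le0.01$. Hence $G=\theta^{-s}G_s$ satisfies $\gamma(G)\ge3/4$ at the end of the stage.

The set $G$ contains the ball of radius $1/2$ about the origin. Otherwise it would lie in a halfspace $\{\ip e{\cdot}\le1/2\}$ with $\|e\|=1$, which has measure less than $0.7$. In particular $0\in G_s$, which says that $h_i\ge b_s$ for all pairs.

Now let $g\in G_s$ satisfy $\ip g{a_s-a_{s+1}}\le b_s-b_{s+1}$. For every pair,
\[
b_{s+1}+\ip g{x_i-a_{s+1}}\le b_s+\ip g{x_i-a_s}\le h_i,
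\]
so $g$ lies in the cell of the next anchor. For $g=\theta^{s+1}z$, the two conditions on $g$ read $z\in10G$ and $\ip z{u_s}\le0.99d$. The set $10G=G+9G$ contains all points within distance $4.5$ of $G$. By (\ref{conc}), the first condition fails with probability at most $\frac43e^{-4.5^2/4}<0.01$. Since $\|u_s\|^2\le kd$, the second fails with probability less than $0.01$ by Chebyshev's inequality.
\qed

\subsection{Bounding the minimum}

Put $\rho=6\sqrt{TL}$. By (\ref{par}), $\rho\le\sqrt d/100$. Call stage $s$ \emph{good} if the following hold.\smallskip

(G1) $\|v_{s,j}\|^2\ge d/2$ for all $j$.

(G2) Each correction $\delta$ of stage $s$ has $\|\delta\|\le\rho$. If it was made in epoch $j$, then $|\ip\delta{v_{s,j+1}+\dots+v_{s,k}}|\le d/100$.

(G3) For $w\ge1$, each vector $v=v_{s-w,i}$ and each correction $\delta$ of stage $s-w$ satisfy $|\ip v{u_s}|\le2^wd/50$ and $|\ip\delta{u_s}|\le2^wd/100$.

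\begin{lemma}\label{l-good}
If the earlier stages are good, then stage $s$ is good with positive probability.
\end{lemma}
\proof
The probability space is finite. The vector $\xi$ is distributed as the conditional expectation of $z$ given the signs of its coordinates, and $\Pi z=\EE[z\mid\Pi z]$. By Jensen's inequality,
\begin{equation}\label{order}
\EE\,\psi(\Pi\xi)\le\EE\,\psi(z)
\end{equation}
for every convex $\psi$ and every orthogonal projection $\Pi$. In particular, given the past, each $v_{s,j}$ has mean zero and satisfies, for all $y$,
\begin{equation}\label{subg}
\EE\ip y{v_{s,j}}^2\le\|y\|^2,\qquad \EE\,e^{\ip y{v_{s,j}}}\le e^{\|y\|^2/2}.
\end{equation}

\emph{Earlier vectors.} Fix $v=v_{s-w,i}$. The sums $M_j=\ip v{v_{s,1}+\dots+v_{s,j}}$ form a martingale with $\EE M_k^2\le kd$. By Doob's inequality, $v$ becomes frozen with probability at most $10^4k4^{-w}/d\le4^{-w}$. So the expected number of frozen vectors from earlier stages is at most $k/3$. With probability at least $29/30$ there are at most $10k$ of them, and then at most $11k\le d/100$ vectors are frozen in all.

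By (\ref{subg}), a given increment of $M$ exceeds $2^wd/100$ in absolute value with probability at most $2\exp(-4^wd/20000)$. The sum of these probabilities over all $w$, $i$ and $j$ is less than $0.01$. Since $M$ stops moving once $v$ is frozen, outside this event we have $|\ip v{u_s}|\le2^wd/50$.

\emph{Lengths.} Suppose that $I-\Pi$ has rank at most $d/100$. By (\ref{order}), $\EE\exp(\|(I-\Pi)\xi\|^2/4)\le2^{d/200}$. Hence $\|(I-\Pi)\xi\|^2\le d/10$, except with probability $e^{-d/50}$. In that case $\|\Pi\xi\|^2\ge(2/\pi-1/10)d\ge d/2$. Over the $k$ epochs, this adds less than $0.01$ to the probability of failure.

\emph{Sizes of corrections.} The cell of a pending pair is determined before $v_{s,j}$ is drawn. Let $C$ be this cell, multiplied by $\theta^{-s}$. It is convex, and $\gamma(C)\ge q^{-5T}$ by Lemma~\ref{l-epoch}. The function $\exp(\dist(\cdot,C)^2/4)$ is convex, so (\ref{conc}) and (\ref{order}) give
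\[
\Pr\big[\dist(v_{s,j},C)>\rho\big]\le q^{5T}e^{-\rho^2/4}\le q^{-4}.
\]
A stage has at most $kTq\le q^3$ corrections. So all of them have norm at most $\rho$, except with probability $1/q$.

\emph{Later movement.} Let $\delta$ be a correction of stage $s-w$, where $w\ge0$, with $\|\delta\|\le\rho$. Consider its inner product with the sum of those $v_{s,j}$ that are drawn after it. By (\ref{subg}) and (\ref{par}), this exceeds $2^wd/100$ in absolute value with probability at most
\[
2\exp\Big(-\frac{4^wd^2}{2\cdot10^4\,k\rho^2}\Big)
=2\exp\Big(-\frac{4^wd^2}{72\cdot10^4\,kTL}\Big)\le2q^{-4^{w+1}}.
\]
Summing over at most $q^3$ corrections for each $w$ gives at most $3/q$.

The total probability of failure is at most $1/30+0.02+4/q<1$.
\qed

From now on we fix, stage after stage, an outcome in which every stage is good.

\begin{lemma}\label{l-min}
Every piece $\ell$ satisfies $\ell(x^*)\le0$.
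\end{lemma}
\proof
Let $\ell$ be made in epoch $j$ of stage $s$. Write its slope as $\theta^s(v+\delta)$ with $v=v_{s,j}$, and let $(a,2b_s)$ be the guard of that epoch. Then $\ell(a)\le2b_s$, and
\[
x^*-a=-\theta^s\Big(v+\sum_{i>j}v_{s,i}+\sum_{w=1}^{S-1-s}\theta^wu_{s+w}\Big).
\]
The vector $v$ is orthogonal to $v_{s,i}$ for $i>j$. Using (G1)--(G3), we obtain
\[
\theta^{-2s}\ell(x^*)\le\frac d5-\frac d2+\rho\sqrt d+\frac d{100}+\frac{3d}{100}\sum_{w\ge1}(2\theta)^w<0.
\]
\qed

\begin{corollary}\label{c-main}
Assume (\ref{par}). For every deterministic procedure that makes $kTS$ rounds of at most $q$ value queries, there is a convex, $2\sqrt d$-Lipschitz function $f\ge0$ such that
\begin{itemize}
\item[(a)] $f(0)\le d/10$, and $f(x^*)=0$ for some $x^*$ with $\|x^*\|\le2\sqrt{kd}$;
\item[(b)] $f\ge100^{1-S}d/10$ at every point that the procedure queries when run on $f$.
\end{itemize}
If $T=1$, the same holds for procedures that also receive subgradients.
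\end{corollary}
\proof
The function $f$ is the maximum of $0$ and the pieces. Their slopes have norm at most $\sqrt d+\rho$, and they lie below the first anchor $(0,d/10)$. Also $\|x^*\|\le\sum_s\theta^s\sqrt{kd}$. The rest follows from Lemmas~\ref{l-epoch}, \ref{l-anchor} and~\ref{l-min}.
\qed

\subsection{Bounding the number of rounds}

For $L\le c_0d$, each of the following choices satisfies (\ref{par}):
\begin{align}
k=T&=\lfloor c_0d/L\rfloor&&\text{(values only)},\label{ch1}\\
T=1,\quad k&=\lfloor c_0\min\{d,(d/L)^2\}\rfloor&&\text{(values and subgradients)}.\label{ch2}
\end{align}
They remain valid if $k$ is decreased. We treat the output of an algorithm as a query in one extra round. Corollary~\ref{c-main} then applies to every algorithm with fewer than $kTS$ rounds.

\medskip\noindent{\bf Lower bounds in Theorems \ref{t1} and \ref{t2}.}~ By symmetry assume $m\ge n$, and let $d=m-1$. Let $Y$ be the unit ball, and put
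\[
X=\{(x,t)\in\RR^d\times\RR:\ \|x\|\le2\sqrt{kd},\ f(x)\le t\le d\},\qquad F((x,t),y)=t/d.
\]
By Corollary~\ref{c-main}(a) and the Lipschitz bound, $X$ contains the ball of radius $\sqrt d/10$ about $(0,d/2)$. It lies in the ball of radius $2d$ about the origin. After $X$ is scaled by $10/\sqrt d$, (A1) holds with $R=20\sqrt N$. Also $0\le F\le1$ and $\min F=0$.

One value of $f$ answers a membership call. One value and one subgradient answer a separation call. An $\eps$-saddle point yields a point $x$ with $f(x)\le\eps d$. Let $S$ be the largest integer with $100^{1-S}/10>\eps$, so that $S=\Omega(\ln\frac1\eps)$. By Corollary~\ref{c-main}(b), at least $kTS$ rounds are needed. The choices (\ref{ch1}) and (\ref{ch2}) give the two bounds.
\qed

\noindent{\bf Proof of Theorem \ref{t3}(ii) and (iii).}~ Let $d=N$. The function $f(2\sqrt{kd}\,x)/(4d\sqrt k)$ is $1$-Lipschitz and has a zero in the unit ball. At all queries it is at least $100^{1-S}/(40\sqrt k)$. For the first bound in each part, take $S=1$, and decrease $k$ in (\ref{ch2}) or (\ref{ch1}) to $\lfloor(50\eps)^{-2}\rfloor$ if it is larger. For $\eps\le1/N$, keep $k$ and note that $1/\sqrt k\ge\sqrt\eps$. The largest $S$ with $100^{1-S}>40\sqrt\eps$ is then admissible, and it is $\Omega(\ln\frac1\eps)$.
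\qed

\subsection{Using sparse slopes on the cube}

We now prove Theorem~\ref{t3}(i), with $d=N$. We use Lemmas~\ref{l-round} and~\ref{l-epoch} with $T=1$ and a different measure. Let $p=\lceil2800L\rceil$ and $k=\lfloor d/(100p)\rfloor$. Let $\omega$ be uniform in $\{\pm e_1,\dots,\pm e_d\}^p$, and let $\bar\omega$ be the average of its $p$ entries. Talagrand's inequality \cite[Proposition 2.1.1]{Tal95} states that, for the Hamming distance $d_H$ and every nonempty set $A$ of tuples,
\begin{equation}\label{ham}
\Pr[d_H(\omega,A)\ge t]\le e^{-t^2/p}/\Pr[A].
\end{equation}
Put $\lambda_s=8^{-s}$ and $b_s=\lambda_s^2/4$, and let $\mu_s$ now be the law of $\lambda_s\bar\omega$. We start with $\phi=0$ and $a_0=0$. The invariant is that, at the beginning of stage $s$, all pairs satisfy
\begin{equation}\label{inv}
h_i\ge b_s+\lambda_s\|x_i-a_s\|_\infty.
\end{equation}

At the beginning of the stage, append the anchor $(a_s,b_s)$. By (\ref{inv}), its cell has $\mu_s$-measure one. Replace $\phi$ by $\max\{\phi,W_s\}$, where $W_s(x)=\lambda_s(\|x-a_s\|_\infty-\lambda_s)$. By (\ref{inv}), this does not change $\phi$ at past queries. There are no guards.

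In each of the $k$ epochs, answer one round and then choose a tuple $\omega$ as follows. Call an entry \emph{fresh} if its coordinate has not occurred earlier in this tuple or in an earlier tuple of the stage. For a random $\omega$, the expected number of entries that are not fresh is at most $p/100$. So there are at most $p/20$ of them with probability at least $4/5$. For a pending pair with cell $C$, the set $A=\{\omega':\lambda_s\bar\omega'\in C\}$ has probability at least $q^{-5}$. By (\ref{ham}), $d_H(\omega,A)\le p/20$ except with probability $q^{-2}$. Hence some $\omega$ has the first property and also the second for all pending pairs. Choose it, and settle each pending pair with a slope $\lambda_s\bar\omega'$, where $\omega'\in A$ and $d_H(\omega,\omega')\le p/20$.

Let $u_s$ be the sum of all fresh entries of the stage, and put $a_{s+1}=a_s-\lambda_su_s/2$. Then $\|u_s\|_\infty\le1$. In each $\omega'$, at least $0.9p$ entries have inner product $1$ with $u_s$. Therefore $\ip{\bar\omega'}{u_s}\ge0.8$.

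At the end of the stage, the anchor's cell has measure more than $1/2$. It is convex and $\mu_s$ is symmetric, so it contains $0$. Thus all pairs have $h_i\ge b_s$. They also have $h_i\ge W_s(x_i)$: the new real pairs because $h_i\ge\phi(x_i)$, and the others by (\ref{inv}). Hence
\[
h_i\ge\tfrac78b_s+\tfrac18W_s(x_i)\ge\lambda_s^2/32+\lambda_{s+1}\|x_i-a_{s+1}\|_\infty,
\]
which gives (\ref{inv}) for the next stage.

Let $f$ be the final $\phi$, and let $x^*=a_S$. Then $f$ is $1$-Lipschitz in $\ell_\infty$. For every $s$ we have $\|x^*-a_s\|_\infty\le\frac47\lambda_s$. So $x^*$ lies in the cube and $W_s(x^*)\le0$. A piece $\ell$ of stage $s$ lies below the anchor, so
\[
\ell(x^*)\le b_s-0.4\lambda_s^2+\tfrac47\lambda_s\lambda_{s+1}<0.
\]
Thus $f(x^*)=0$, while all answers in $kS$ rounds are at least $64^{1-S}/4$. Taking the largest $S$ for which this exceeds $\eps$ completes the proof.
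\qed

\section{Matching upper bounds}

Translate $X$ and $Y$ so that their known balls are centered at the origin. Put $\sigma=\eps/12$, and let $Z$ be the closure of $(1-2\sigma)(X\times Y)$. A \emph{cut} at a point $\zeta_t=(x_t,y_t)$ is a vector $g_t$ of one of two kinds.
\begin{itemize}
\item A \emph{feasibility cut} is nonzero and has $\ip{g_t}{\zeta-\zeta_t}\le0$ for all $\zeta\in Z$.
\item A \emph{payoff cut} has $\zeta_t\in X\times Y$ and $F(x_t,y)-F(x,y_t)\le\ip{g_t}{\zeta_t-\zeta}+\sigma$ for all $\zeta=(x,y)\in X\times Y$.
\end{itemize}
If a payoff cut is zero, then $\zeta_t$ is an $\eps$-saddle point and we stop. Let $B$ be the ball of radius $3R$ about the origin. The \emph{localization set} is the intersection of $B$ with all the halfspaces $\ip{g_t}{\zeta-\zeta_t}\le0$. The next lemma is the certificate argument of \cite{NOR10}.

\begin{lemma}\label{l-cert}
Once the localization set has volume less than $(\sigma/24R^2)^N\vol(B)$, an $\eps$-saddle point can be computed without further calls.
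\end{lemma}
\proof
Let $P\supseteq Z$ be the intersection of $B$ with the halfspaces of the feasibility cuts. Put $\alpha=\sigma/4$ and fix $\zeta\in P$. The set $Z$ contains a ball of radius $1/(2R)$. Hence $(1-\alpha)\zeta+\alpha Z\subseteq P$ has larger volume than the localization set. So some point $(1-\alpha)\zeta+\alpha\zeta'$ with $\zeta'\in Z$ violates a payoff cut $g_t$. Then
\[
(1-\alpha)\ip{g_t}{\zeta_t-\zeta}\le-\alpha\ip{g_t}{\zeta_t-\zeta'}\le\alpha(2+\sigma),
\]
and so $\ip{g_t}{\zeta_t-\zeta}\le\sigma$.

By the minimax theorem, there are convex weights $w_t$ on the payoff cuts with $\sum_tw_t\ip{g_t}{\zeta_t-\zeta}\le\sigma$ for all $\zeta\in P$. They can be found from the cuts alone. The point $(\hat x,\hat y)=\sum_tw_t\zeta_t$ satisfies $F(\hat x,y)-F(x,\hat y)\le2\sigma$ for $(x,y)\in Z$. For any $y\in Y$, concavity and (A2) give $F(\hat x,y)\le F(\hat x,(1-2\sigma)y)+4\sigma$, and similarly for $x$. So the gap over $X\times Y$ is at most $10\sigma\le\eps$.
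\qed

A cut at the centroid reduces the volume by a constant factor \cite{Gru60}. Hence $O(N\ln\frac R\eps)$ cuts suffice.

In the separation model, we obtain a cut by testing $x_t/(1-\sigma)$ and $y_t/(1-\sigma)$. If one test fails, its hyperplane gives a feasibility cut. Otherwise $\zeta_t$ is an interior point, and the subgradient together with the negated supergradient gives a payoff cut.

\subsection{Cuts from membership calls}

\begin{lemma}\label{l-grad}
Let $\psi$ be convex on a convex set in $\RR^d$, and $\Lambda$-Lipschitz on a ball of radius $r$ about $x$ contained in that set. Suppose that $\psi(x)$ is known to within $\Lambda r$, and that one call compares a value of $\psi$ with a given number. Let $M\ge8$ be a power of two. Then $O(d\ln^2M)$ calls find a vector $g$ such that, for all $x'$ in the domain,
\[
\psi(x')\ge\psi(x)+\ip g{x'-x}-2\Lambda r-7\sqrt d\,\Lambda\|x'-x\|/M.
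\]
\end{lemma}
\proof
Put $y_0=x$ and $r_i=rM^{-3i}$. In step $i$, take the segment parallel to $e_i$ with midpoint $y_{i-1}$ and length $(M+1)r_i$, and divide it into $M+1$ equal parts. Let $s_0,\dots,s_M$ be the slopes of $\psi$ over these parts.

By induction, $\psi(y_{i-1})$ is known to within $\Lambda r_{i-1}$. So $O(\ln M)$ comparisons give the value at any division point to within $\Lambda r_i/(2M)$. This yields estimates $\hat s_j$ with error at most $\Lambda/M$. Starting from the index interval $[0,M]$, repeatedly keep the half over which $\hat s$ increases less. This uses $O(\ln M)$ estimates and finds $j$ with $\hat s_{j+1}-\hat s_j\le4\Lambda/M$. Let $y_i$ be the common endpoint of parts $j$ and $j+1$, and put $g_i=\hat s_j$.

We have $\|y_d-y_i\|\le r_i/M$ for all $i$. Let $g'$ be a subgradient at $y_d$. Comparing $\psi(y_d)$ with $\psi(y_d\pm r_ie_i)$ gives $s_j-2\Lambda/M\le g'_i\le s_{j+1}+2\Lambda/M$. Hence $\|g-g'\|_\infty\le7\Lambda/M$. The subgradient inequality at $y_d$ now gives the claim.
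\qed

In the membership model, we again test $x_t/(1-\sigma)$ and $y_t/(1-\sigma)$. Suppose that one test fails, say the first. The gauge of $X$ is $R$-Lipschitz, at least $1-\sigma$ at $x_t$, and at most $1-2\sigma$ on the projection of $Z$. One membership call compares a value of the gauge with a given number. After an initial bisection, Lemma~\ref{l-grad} with total error at most $\sigma/2$ gives a feasibility cut.

If both tests succeed, then $F(\cdot,y_t)$ and $-F(x_t,\cdot)$ are $(4R/\sigma)$-Lipschitz within distance $\sigma/(2R)$ of $x_t$ and $y_t$. Two applications of the lemma, each with error at most $\sigma/2$, give a payoff cut.

In both cases $M$ and $1/r$ can be taken polynomial in $NR/\eps$. A cut therefore costs $O(N\ln^2\frac{NR}\eps)$ calls. This completes the proof of Theorem~\ref{t1}.

\subsection{Using more than $2^{\sqrt N}$ calls per round}

We use three known results.
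\begin{itemize}
\item There is $w=\ln^{O(1)}N$ such that $w^{-1}\EE\|z\|_K\le\EE\|V\|_K\le w\,\EE\|z\|_K$ for every isotropic log-concave vector $V$ in $\RR^N$ and every gauge $\|\cdot\|_K$. Here $z$ is standard Gaussian. This is due to Bizeul and Klartag \cite{BK25}; the upper estimate goes back to Eldan and Lehec \cite{EL14}.
\item A set $U$ with $\EE\sup_{u\in U}\ip uz\le w$ has a Euclidean $\delta$-net of size $\exp(O(w^2/\delta^2))$. This is Sudakov's inequality \cite{LT91}.
\item For a probability measure and a family of VC dimension $D$, some set of $O(\frac D\alpha\ln\frac2\alpha)$ points meets every member of measure at least $\alpha$ \cite{BEHW89}.
\end{itemize}

\begin{lemma}\label{l-net}
For every convex body $K\subseteq\RR^N$ and $1\le\tau\le N$, there is a set of $\exp(O(w^4\sqrt{\tau N}))$ points that meets every convex subset of $K$ of volume at least $e^{-\tau}\vol(K)$.
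\end{lemma}
\proof
Let $p=\lceil64w^4\sqrt{N/\tau}\rceil$, and let $\nu$ be the law of the average $\bar V$ of $p$ independent uniform points of $K$. Let $K'$ be a convex subset as in the statement. Choose affine coordinates in which the uniform distribution on $K'$ is isotropic. Then $\EE\|z\|_{K'}\le w$.

With probability at least $e^{-\tau p}$, all $p$ points lie in $K'$. Given this event, $\sqrt p\,\bar V$ is isotropic and log-concave. So $\EE\|\bar V\|_{K'}\le w^2/\sqrt p\le1/8$ and $\EE\|\bar V\|^2=N/p$. Put $r=2\sqrt{N/p}$. With conditional probability at least $1/2$, we have both $\|\bar V\|_{K'}\le1/2$ and $\|\bar V\|\le r$.

By Sudakov's inequality, the polar of $K'$ contains a $1/(4r)$-net $U$ of itself with $|U|\le M=\exp(O(w^2N/p))$. Let
\[
A=\{x:\ \|x\|\le r,\ \ip ux\le1/2\text{ for all }u\in U\}.
\]
Every $x\in A$ has $\|x\|_{K'}\le3/4$, so $A\subseteq K'$. Also $\nu(A)\ge e^{-\tau p}/2$.

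In the original coordinates, $A$ is the intersection of an ellipsoid with at most $M$ halfspaces. The family of such sets has VC dimension $(NM)^{O(1)}$. So one set of $\exp(O(\tau p+w^2N/p+\ln N))$ points meets all of them that have measure at least $e^{-\tau p}/2$.
\qed

Let $\tau=c'(\ln q)^2/(w^8N)$ for a small constant $c'$. If $\tau<1$, we cut at the centroid. Otherwise the lemma, applied to the localization set, gives at most $q/2$ points. We obtain cuts at all of them in two rounds. The interior of the new localization set is convex and contains none of these points, so the volume drops by a factor $e^{-\tau}$. By Lemma~\ref{l-cert}, $O(\frac N\tau\ln\frac R\eps)$ rounds suffice. This completes the proof of Theorem~\ref{t2}.

\section{Conclusion}

We determined, up to logarithmic factors, the number of rounds that a deterministic algorithm with polynomially many processors needs to approximate a saddle point over convex sets. It is $N^2$ with membership oracles and $N$ with separation oracles, the same as with one processor. Any substantial gain from parallel oracle calls must therefore come from randomization.

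Two gaps remain. In the membership model, our bounds match only when $\ln q$ is polylogarithmic in $N$, and we do not know whether $(N/\ln q)^2$ is attainable for larger $q$. On the cube at constant accuracy, a factor $\ln q$ separates Theorem~\ref{t3}(i) from the sequential complexity. The adversary needs only a measure on slopes with a concentration property, so it may also be useful for other norms and other classes of games.

\end{document}
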